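\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{step}{Step}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\K{\mathcal{K}}
\def\T{\mathcal{T}}
\def\Rem{\mathcal{R}}
\def\Num{\mathcal{N}}
\def\dd{\,\mathrm{d}}
\def\eps{\varepsilon}

\title{A nucleus of charge $Z\ge 1$ binds fewer than\\
$\min\{1.08\,Z+5,\ Z+2Z^{2/3}\}$ electrons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the number $N_c$ of non-relativistic electrons in the most negative ion of nuclear charge $Z$ satisfies $N_c<1.08\,Z+5$ for all $Z>0$, and $N_c<Z+2Z^{2/3}$ for all $Z\ge1$. Together these bounds improve, for every $Z\ge1$, the estimates $1.22\,Z+3Z^{1/3}$ of Nam and $1.1185\,Z+4Z^{1/3}$ of Hundertmark, Pattakos and Schulz. The second bound has the optimal leading coefficient. The proofs combine Lieb's multiplier method with a weighted virial identity, and with the fact that the most negative ion cannot lower its energy by accepting another electron.
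\end{abstract}

\section{Introduction}

We study $N$ non-relativistic electrons in the field of a point nucleus of real charge $Z>0$. In atomic units the Hamiltonian is
\[
H_{N,Z}=\sum_{i=1}^N\Big(-\frac12\Delta_i-\frac{Z}{|x_i|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}
\qquad\text{on }\bigwedge^N L^2(\R^3;\C^2).
\]
Let $E(N,Z)$ be the infimum of its spectrum. By the HVZ theorem \cite{RS78} the essential spectrum starts at $E(N-1,Z)$. Hence $E(N,Z)\le E(N-1,Z)$, and a ground state exists if this inequality is strict. We write $N_c=N_c(Z)$ for the largest $N$ such that $E(N,Z)$ is an eigenvalue, so ground states at the threshold are counted too. Zhislin \cite{Zh60} proved that $N_c\ge Z$. The \emph{ionization conjecture} says that $N_c-Z$ is bounded, and its sharp form says that $N_c-Z$ is at most $1$ or $2$.

For large $Z$, Lieb, Sigal, Simon and Thirring (1988) \cite{LSST88} proved that $N_c/Z\to1$. Fefferman and Seco \cite{FS90} and Seco, Sigal and Solovej \cite{SSS90} (1990) made this quantitative, which led to the bound $O(Z^{5/7})$ on the excess charge. A recent preprint by OpenAI (2026) \cite{OA26} obtains $N\le Z+C$ whenever $Z\ge1$ and $E(N,Z)<E(N-1,Z)$. The constants in these statements are unspecified, so they give no bound for any particular atom.

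Explicit bounds begin with Lieb's inequality $N_c<2Z+1$ (1984) \cite{Li84}. Nam (2012) \cite{Na12} obtained $1.22\,Z+3Z^{1/3}$. For strictly bound electrons, Hundertmark, Pattakos and Schulz (2025) \cite{HPS25} lowered this to
\[
1.2072\,Z+2.96\,Z^{1/3}\quad(Z\ge2),\qquad 1.1185\,Z+4Z^{1/3}\quad(Z\ge4).
\]
There are also finer results on individual light ions, such as Liang's proof \cite{Lia26} that He$^-$ has no ground state. We prove the following two bounds.

\begin{theorem}[Linear bound]\label{thm:linear}
Let $Z>0$. If $H_{N,Z}$ has a ground state, then
\[
N<1.08\,Z+5.
\]
\end{theorem}

\begin{theorem}[Explicit asymptotic neutrality]\label{thm:neutral}
Let $Z\ge1$. If $H_{N,Z}$ has a ground state, then
\[
N<Z+2Z^{2/3}.
\]
\end{theorem}

\begin{remark}
Theorem \ref{thm:linear} is better than all the explicit bounds quoted above when $Z\ge5$. The upper bounds on the integer $N-Z$ compare as follows.
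\begin{center}\upshape
\begin{tabular}{c|cccc}
$Z$ & \cite{Li84} & \cite{Na12} & \cite{HPS25} & Theorem \ref{thm:linear}\\ \hline
$10$ & $10$ & $8$ & $8$ & $5$\\
$36$ & $36$ & $17$ & $17$ & $7$\\
$118$ & $118$ & $40$ & $33$ & $14$
\end{tabular}
\end{center}
\end{remark}

\begin{remark}
The coefficient of $Z$ in Theorem \ref{thm:neutral} is optimal, since $N_c\ge Z$. For $Z\ge16000$, Theorem \ref{thm:neutral} is stronger than Theorem \ref{thm:linear}.
\end{remark}

\begin{remark}
We do not reach the sharp conjecture, nor an explicit bound on $N_c-Z$ that is independent of $Z$. As a statement about the limit $Z\to\infty$, Theorem \ref{thm:neutral} is stronger than the bound $O(Z^{5/7})$ and weaker than the bound in \cite{OA26}. Its advantage is that it holds for every $Z\ge1$ with a small constant.
\end{remark}

We now describe the proofs. Let $\Psi$ be a normalized ground state and let $\langle\,\cdot\,\rangle$ be the expectation in $\Psi$. Let $\gamma=\sum_k\lambda_k|u_k\rangle\langle u_k|$ be the spectral decomposition of its one-body density matrix, and let $\rho$ be its density. Pauli's principle says that $0\le\lambda_k\le1$. We put
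\[
M_p=\int_{\R^3}|x|^p\rho(x)\dd x,
\]
and we write $q(\gamma)=\sum_k\lambda_kq(u_k)$ for a one-body quadratic form $q$.

Lieb tested the Schr\"odinger equation with the weight $|x|$, Nam used $|x|^2$, and \cite{HPS25} used powers up to $|x|^3$. We keep the weight $|x|^3$ and \emph{subtract} a multiple of the virial identity for the vector field $|x|^3x$. This trades most of the radial kinetic energy for a better interaction kernel. Weighted virial identities were used for the ionization problem, with the opposite sign, by Lenzmann and Lewin \cite{LL13}.

\begin{lemma}\label{le:basic}
If $E(N,Z)<E(N-1,Z)$, then
\[
\K(\gamma)+\Big\langle\sum_{i\ne j}k(x_i,x_j)\Big\rangle\le16\,ZM_2 .
\]
Here, with $\partial_r$ and $\nabla_\perp$ the radial and tangential parts of the gradient,
\begin{align*}
\K(u)&=\int_{\R^3}\Big(|x|^3|\partial_ru|^2+7|x|^3|\nabla_\perp u|^2-18|x||u|^2\Big)\dd x,\\
k(x,y)&=9\,\frac{|x|^3+|y|^3}{|x-y|}-\frac{(|x|^3x-|y|^3y)\cdot(x-y)}{|x-y|^3}.
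\end{align*}
\end{lemma}

The form $\K$ can be negative only on $s$-waves, and Pauli's principle will control it. The numbers in Theorem \ref{thm:linear} come mainly from the next inequality for classical points.

\begin{proposition}\label{pro:kernel}
If $x_1,\dots,x_N\in\R^3\setminus\{0\}$ have distinct lengths, then
\[
\sum_{i\ne j}k(x_i,x_j)\ge\Big(\frac{400}{27}N-68\Big)\sum_{i=1}^N|x_i|^2 .
\]
\end{proposition}

Theorem \ref{thm:neutral} needs a further idea. The arguments in \cite{Li84,Na12,HPS25} discard a non-negative term, namely the energy cost of removing an electron. When $N=N_c$, this term can be bounded from below by a mean-field energy (Lemma \ref{le:add}). That bound cancels the contribution of the inner $Z$ electrons up to an error of order $N^{4/3}$. The outer $N-Z$ electrons leave a positive term $(N-Z)^2/2$.

Sections \ref{sec:linear} and \ref{sec:neutral} contain the proofs of the two theorems. Proposition \ref{pro:kernel} is proved in Section \ref{sec:kernel}. One elementary inequality is checked in the Appendix.

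\section{Proof of Theorem \ref{thm:linear}: the linear bound}\label{sec:linear}

\subsection{Lieb's method}

Write $z=(x,\sigma)$ for a space-spin variable, and set
\[
\Xi(z)=\sqrt N\,\big(H_{N-1,Z}-E(N,Z)\big)^{1/2}\Psi(z,\cdot),\qquad
\Rem_w=\int w(x)\|\Xi(z)\|^2\dd z .
\]
Let $w\ge0$ be a bounded Lipschitz weight. Test the eigenvalue equation with $\sum_iw(x_i)\Psi$ and take the real part. This gives
\begin{multline}\label{eq:lieb}
\Rem_w+\frac12\sum_i\int w(x_i)|\nabla_i\Psi|^2-\frac14\int\rho\,\Delta w\\
-Z\int\frac{w\rho}{|x|}+\Big\langle\sum_{i<j}\frac{w(x_i)+w(x_j)}{|x_i-x_j|}\Big\rangle=0 .
\end{multline}
Take $w=|x|/(1+\eps|x|)$, for which $\Delta w=2|x|^{-1}(1+\eps|x|)^{-3}$, and let $\eps\downarrow0$. By monotone convergence, \eqref{eq:lieb} holds for $w=|x|$ with all terms finite. In terms of the form
\[
\T(u)=\frac12\int\big|\nabla(|x|^{1/2}u)\big|^2=\frac12\int|x||\nabla u|^2-\frac38\int\frac{|u|^2}{|x|},
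\]
it reads
\begin{equation}\label{eq:lieb1}
\Rem_{|x|}+\T(\gamma)+P=ZN+\frac18M_{-1},\qquad
P:=\Big\langle\sum_{i<j}\frac{|x_i|+|x_j|}{|x_i-x_j|}\Big\rangle .
\end{equation}

We use Pauli's principle in the following form. Let $q$ be a quadratic form that is bounded below. Let $\Num_q(\lambda)$ be the largest dimension of a subspace on which $q(u)+\lambda\|u\|^2$ is negative definite. Since $0\le\gamma\le1$, the min-max principle gives
\begin{equation}\label{eq:pauli}
q(\gamma)\ge-\int_0^\infty\Num_q(\lambda)\dd\lambda .
\end{equation}

\begin{lemma}\label{le:moments}
Every ground state satisfies $M_{-1}\le(12N)^{1/3}Z$. If $N\ge1.08\,Z+5$, then also $M_1>10.8$.
\end{lemma}

\begin{proof}
The hydrogenic levels $-Z^2/(2n^2)$ have multiplicity $2n^2$. Filling them shows that the kinetic energy $T$ of $\Psi$ obeys $T-ZM_{-1}\ge-Z^2(3N/2)^{1/3}$. The virial theorem \cite{RS78} gives $2T\le ZM_{-1}$. The first claim follows.

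For the second claim we may assume that $M_1<\infty$. We have $N\ge6$ and $Z\le\frac{25}{27}(N-5)$. The triangle inequality gives $P\ge N(N-1)/2$. Insert this, the first claim and $N^{1/3}\le2+N/27$ into \eqref{eq:lieb1}. The result is
\begin{equation}\label{eq:Tupper}
\T(\gamma)\le0.436N^2-3.64N-2.6 .
\end{equation}
For $b>0$ let $q(u)=\T(u)+\frac{b^2}2\int|x||u|^2-3.2\,b\|u\|^2$. With $\phi=|x|^{1/2}u$, the form $q(u)+\lambda\|u\|^2$ is that of $-\frac12\Delta-(3.2\,b-\lambda)/|x|+b^2/2$ evaluated at $\phi$. Hence
\[
\Num_q(\lambda)\le\sum_{1\le n<3.2-\lambda/b}2n^2,
\]
and \eqref{eq:pauli} gives $q(\gamma)\ge-17.6\,b$. Optimizing in $b$ we find
\[
2\,\T(\gamma)M_1\ge(3.2N-17.6)^2>21.6\,(0.436N^2-3.64N-2.6).
\]
The last step holds because the difference $0.8224N^2-34.016N+365.92$ has negative discriminant. Together with \eqref{eq:Tupper} this proves $M_1>10.8$.
\end{proof}

\subsection{Proof of Lemma \ref{le:basic}}

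The eigenvalue lies below the essential spectrum, so $\Psi$ decays exponentially in the $H^2$ sense \cite{Ag82}. Polynomial weights are therefore allowed. For $w=|x|^3$, formula \eqref{eq:lieb} and $\Rem_w\ge0$ give
\begin{equation}\label{eq:lieb3}
\frac12\sum_i\int|x_i|^3|\nabla_i\Psi|^2-3M_1-ZM_2+\Big\langle\sum_{i<j}\frac{|x_i|^3+|x_j|^3}{|x_i-x_j|}\Big\rangle\le0 .
\end{equation}

Let $X(x)=|x|^3x$. Test the eigenvalue equation with
\[
\sum_i\big(2X(x_i)\cdot\nabla_i+\operatorname{div}X(x_i)\big)\Psi,
\]
take the real part and integrate by parts. We obtain the virial identity
\begin{multline}\label{eq:virial}
\sum_i\int\overline{\nabla_i\Psi}\cdot X'(x_i)\nabla_i\Psi-\frac14\int\rho\,\Delta\operatorname{div}X-ZM_2\\
+\Big\langle\sum_{i<j}\frac{(X(x_i)-X(x_j))\cdot(x_i-x_j)}{|x_i-x_j|^3}\Big\rangle=0 .
\end{multline}
The Jacobian $X'(x)$ has the radial eigenvalue $4|x|^3$ and the double tangential eigenvalue $|x|^3$. Also $\Delta\operatorname{div}X=72|x|$. Lemma \ref{le:basic} is $18$ times \eqref{eq:lieb3} minus $2$ times \eqref{eq:virial}. \qed

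\subsection{Proof of Theorem \ref{thm:linear}}

We first estimate the kinetic term.

\begin{lemma}\label{le:kinetic}
If $0\le\gamma\le1$ and the terms below are finite, then
\[
\K(\gamma)+6M_2\ge6M_1-64.6 .
\]
\end{lemma}

\begin{proof}
Let $q(u)=\K(u)+6\int(|x|^2-|x|)|u|^2$. Consider $u=|x|^{-2}v(\log|x|)Y(x/|x|)$, where $Y$ is a normalized spherical harmonic of degree $\ell$. Then
\[
q(u)+\lambda\|u\|^2=\int_\R\Big(|v'|^2+(6e^t+\lambda e^{-t}-B)|v|^2\Big)\dd t,\qquad B=20-7\ell(\ell+1).
\]
Only $\ell=0$ and $\ell=1$ contribute to $\Num_q$, with $B=20$ and $B=6$. Put $y=(6\lambda)^{1/4}$. For a suitable $t_0$,
\[
6e^t+\lambda e^{-t}=2y^2\cosh(t-t_0)\ge2y^2+y^2(t-t_0)^2 .
\]
By comparison with the harmonic oscillator, the number of negative directions is at most the number of integers $j\ge0$ with $2y^2+(2j+1)y<B$.

Let $y(s)=(\sqrt{s^2+8B}-s)/4$ be the positive root of $2y^2+sy=B$. The function $y(s)^4$ is convex. So each channel contributes to the integral in \eqref{eq:pauli} at most
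\[
\frac16\sum_{j\ge0}y(2j+1)^4\le\frac1{12}\int_0^\infty y(s)^4\dd s
=\frac1{12}\int_0^{\sqrt{B/2}}(By^2+2y^4)\dd y=\frac{\sqrt2}{90}B^{5/2}.
\]
Including spin, there are two channels with $\ell=0$ and six with $\ell=1$. Therefore $q(\gamma)\ge-\frac{\sqrt2}{45}(20^{5/2}+3\cdot6^{5/2})>-64.6$.
\end{proof}

Now suppose that $H_{N,Z}$ has a ground state and that $N\ge1.08\,Z+5$. Then
\[
\tfrac{400}{27}N-68-16Z\ge\tfrac{2000}{27}-68>6 .
\]
If $E(N,Z)<E(N-1,Z)$, Lemma \ref{le:basic} and Proposition \ref{pro:kernel} give $\K(\gamma)+6M_2\le0$. On the other hand, Lemmas \ref{le:moments} and \ref{le:kinetic} give $\K(\gamma)+6M_2>0.2$. This is a contradiction.

If $E(N,Z)=E(N-1,Z)$, we perturb the operator. Choose a symmetric function $0\le W\in C_c^\infty(\R^{3N})$ with $\langle W\rangle>0$. For $\delta>0$, the operator $H_{N,Z}-\delta W$ has the same essential spectrum as $H_{N,Z}$, and its ground state energy $E_\delta$ is less than $E(N-1,Z)$. So it has an exponentially decaying ground state $\Psi_\delta$.

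Replace $\Psi$ and $E(N,Z)$ by $\Psi_\delta$ and $E_\delta$. Then \eqref{eq:lieb1}, \eqref{eq:lieb3}, \eqref{eq:virial} and the virial theorem hold up to errors $O(\delta)$, because $W$ has compact support. The quadratic inequality in the proof of Lemma \ref{le:moments} is strict, so $M_1>10.8$ still holds for small $\delta$. We arrive at $0.2<\K(\gamma)+6M_2\le O(\delta)$, which fails as $\delta\to0$. \qed

\section{Proof of Theorem \ref{thm:neutral}: the optimal leading term}\label{sec:neutral}

In this section $N=N_c$. Then $E(N+1,Z)=E(N,Z)$, since otherwise $H_{N+1,Z}$ would have a ground state.

\subsection{Adding an electron}

The next lemma compares the energies for adding and for removing an electron. These two quadratic forms are familiar from the extended Koopmans theorem of quantum chemistry \cite{DSG74,MPL75}. The freedom to add electrons to the most negative ion is also used, in a different way, in \cite{OA26}.

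\begin{lemma}\label{le:add}
Let $N=N_c$. Let $A$ be an operator on $L^2(\R^3;\C^2)$ such that $\|A\|\le1$ and $|x|^{1/2}A$ is bounded on $H^1$. Let $\rho_A$ be the density of $A\gamma A^*$. Then
\[
\Rem_{|x|}\ge-\T(A\gamma A^*)+Z\int\rho_A-\iint\frac{|x|\,\rho_A(x)\rho(y)}{|x-y|}\dd x\dd y .
\]
\end{lemma}

\begin{proof}
Let $H=\bigoplus_nH_{n,Z}$ act on the fermionic Fock space, and let $E=E(N,Z)$. For $\phi\in H^2$ let $a^*=a^*(\phi)$ and $a=a(\phi)$ be the creation and annihilation operators. From $H\Psi=E\Psi$ and the anticommutation relations we get
\begin{align*}
\langle a(H-E)a^*\rangle-\langle a^*(H-E)a\rangle
&=\big\langle a[H,a^*]+[H,a^*]a\big\rangle\\
&=(\phi,h\phi)-\iint\frac{\overline{\phi(z)}\gamma(z,z')\phi(z')}{|x-x'|}\dd z\dd z',
\end{align*}
where $h=-\frac12\Delta-Z|x|^{-1}+\rho*|x|^{-1}$. The exchange integral is non-negative. The first term on the left is non-negative too, because $H_{N+1,Z}\ge E$. Hence
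\[
\Big\|\int\overline{\phi(z)}\,\Xi(z)\dd z\Big\|^2=\langle a^*(H-E)a\rangle\ge-(\phi,h\phi).
\]
By continuity this holds for all $\phi\in H^1$. Take $\phi=|x|^{1/2}Au_k$, multiply by $\lambda_k$ and sum over $k$. By Bessel's inequality and $\lambda_k\le1$, the sum on the left is at most $\|A^*|x|^{1/2}\Xi\|^2\le\Rem_{|x|}$.
\end{proof}

\subsection{Logarithmic coordinates}\label{sec:log}

Fix a length $R>0$ and write $x=Re^t\omega$ with $|\omega|=1$. From now on $m=\ell+\frac12$, and $P_\ell$ is the Legendre polynomial. The multipole expansion says that
\[
\frac{\sqrt{|x||x'|}}{|x-x'|}=G(t-t',\omega\cdot\omega'),\qquad
G(t,c)=\frac1{\sqrt{2\cosh t-2c}}=\sum_{\ell\ge0}e^{-m|t|}P_\ell(c).
\]
Let $g_s(t)=(4\pi s)^{-1/2}e^{-t^2/4s}$. Let $h_s(c)=\sum_\ell2m\,e^{-\ell(\ell+1)s}P_\ell(c)>0$, which is $4\pi$ times the heat kernel of the unit sphere. For a function $0\le\varphi\le1$ define
\begin{equation}\label{eq:S}
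\begin{aligned}
S(t,c)&=\int_0^\infty\varphi(s)e^{-s/4}g_s(t)h_s(c)\dd s=\sum_{\ell\ge0}S_\ell(t)P_\ell(c),\\
S_\ell(t)&=2m\int_0^\infty\varphi(s)e^{-m^2s}g_s(t)\dd s .
\end{aligned}
\end{equation}
Then $S\ge0$, and $\varphi=1$ gives $S=G$. For $t\ne0$ these series and their $t$-derivatives converge absolutely.

We subtract such kernels to remove the Coulomb singularity, in the spirit of Onsager \cite{On39} and of Conlon, Lieb and Yau \cite{CLY88}. The remainder is treated as follows. Suppose that $F_\ell$ is a positive definite function on $\R$ for each $\ell\ge1$. The matrix $F_\ell(t_i-t_j)P_\ell(\omega_i\cdot\omega_j)$ is then positive semidefinite, by the addition theorem and Schur's product theorem. Thus, for real $b_i$ and distinct $t_i$,
\begin{multline}\label{eq:onsager}
\sum_{i\ne j}b_ib_j\sum_{\ell\ge0}F_\ell(t_i-t_j)P_\ell(\omega_i\cdot\omega_j)\\
\ge\sum_{i,j}b_ib_jF_0(t_i-t_j)-\Big(\sum_{\ell\ge0}F_\ell(0)\Big)\sum_ib_i^2 .
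\end{multline}

\subsection{Proof of Theorem \ref{thm:neutral}}

For $1\le Z\le4$ we have $Z+1\le2Z^{2/3}$, so Lieb's bound $N<2Z+1$ suffices. For $4\le Z\le4.5$ the same bound gives $N\le9<Z+2Z^{2/3}$. For $4.5\le Z\le15000$ we have $0.08\,Z+5\le2Z^{2/3}$, by concavity and a check at the endpoints, so Theorem \ref{thm:linear} suffices.

Assume therefore that $Z>15000$ and, for a contradiction, that
\[
Q:=N-Z\ge2Z^{2/3}.
\]
Then $N>25^3$, and $N<1.0804\,Z$ by Theorem \ref{thm:linear}. We set
\[
\alpha=N^{1/3}>25,\qquad\tau=0.4\,\alpha^{-2}.
\]

\medskip\noindent{\bf The trial operator.} Define the increasing $C^1$ function
\[
f(t)=\frac{e^{\alpha t}}{1+\alpha}\quad(t\le0),\qquad
f(t)=1-\frac{\alpha e^{-t}}{1+\alpha}\quad(t\ge0).
\]
On the whole line it satisfies
\begin{equation}\label{eq:f}
0<f<1,\qquad f'\le\alpha f,\qquad f(t)+\frac{\alpha e^{-t}}{1+\alpha}\ge1 .
\end{equation}
Let $n$ be the image of the measure $\rho(x)\dd x$ under $t=\log(|x|/R)$. It has mass $N$. By continuity we can choose $R$ so that $\int f\dd n=Q$. Then $Z=\int(1-f)\dd n\le RM_{-1}$ by \eqref{eq:f}, and Lemma \ref{le:moments} gives
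\begin{equation}\label{eq:R}
R^{-1}\le M_{-1}/Z\le2.29\,\alpha .
\end{equation}

Regard $\chi=\sqrt{1-f}$ and $\xi=\sqrt f$ as functions of $x$. Let $a_s$ be a Gaussian random variable with mean $s$ and variance $2s$. Its density is $e^{u/2-s/4}g_s(u)$, and $\mathbb E\,e^{-a_s}=1$. Let $U$ be the unitary operator that applies a uniformly random rotation and, independently, multiplies lengths by $e^{a_\tau}$.

The function $|x|^{1/2}\chi$ is constant for $|x|\ge R$, so by Hardy's inequality it is a bounded multiplier on $H^1$. We apply Lemma \ref{le:add} with $A=U\chi$ and average over $U$. Conjugation by $U$ multiplies $\T$ by $e^{-a_\tau}$, which has mean one. By Newton's theorem, the kernel $|x|/|x-x'|$ is replaced by $v_\tau(t-t')$, where
\[
v(u)=\min\{1,e^u\},\qquad v_\tau(u)=\mathbb E\,v(u+a_\tau).
\]
Inserting the result into \eqref{eq:lieb1}, we obtain
\begin{equation}\label{eq:master}
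I_1+I_2+I_3\le\frac18M_{-1},
\end{equation}
where
\begin{align*}
I_1&=P-\iint v_\tau(t-t')\dd n(t)\dd n(t'),\\
I_2&=\iint f(t)v_\tau(t-t')\dd n(t)\dd n(t')-ZQ,\\
I_3&=\T(\gamma)-\T(\chi\gamma\chi).
\end{align*}

We need a formula for $v_\tau$. It solves $\partial_\tau v_\tau=v_\tau''+v_\tau'$, and $v''+v'=2e^u1_{\{u<0\}}-\delta_0$. Hence
\begin{equation}\label{eq:v}
v_\tau(u)=v(u)-e^{-u/2}\kappa(u)+\eta(u),\qquad\kappa(u)=\int_0^\tau e^{-s/4}g_s(u)\dd s,
\end{equation}
where $0\le\eta(u)\le2\int_0^\tau\mathbb P(a_s<-u)\dd s$. Since $a_s$ is Gaussian with positive mean, $\eta(u)+\eta(-u)\le2\tau$.

\medskip\noindent{\bf The term $I_1$.} Take $\varphi(s)=e^{-3s/4}1_{\{s<\tau\}}$ in \eqref{eq:S}, and put
\[
F_\ell(t)=\cosh(t/2)e^{-m|t|}-S_\ell(t).
\]
Let $p$ be the Fourier variable and $\lambda=\ell(\ell+1)+p^2$. Apart from a positive point mass when $\ell=0$, the Fourier transform of $F_\ell$ is
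\[
2m\Big(\frac{\lambda}{\lambda^2+p^2}-\frac{1-e^{-\tau(\lambda+1)}}{\lambda+1}\Big).
\]
This is non-negative because $p^2\le\lambda$. So every $F_\ell$, including $F_0$, is positive definite.

Next we estimate the diagonal. We use the convexity of $\operatorname{erfc}$ on $[0,\infty)$ and the bound $\sum_\ell2me^{-m^2s}\le2/s$ for $s\le1$. They give
\[
\sum_\ell F_\ell(0)\le\sum_\ell\operatorname{erfc}(m\sqrt\tau)+\int_0^\tau\frac{3s}4\cdot\frac2s\,\frac{\dd s}{\sqrt{4\pi s}}
\le\frac1{\sqrt{\pi\tau}}+\sqrt\tau\le0.894\,\alpha .
\]
Now $P=\langle\sum_{i\ne j}\cosh\frac{t_i-t_j}2\,G(t_i-t_j,\omega_i\cdot\omega_j)\rangle$ and $S\ge0$. Apply \eqref{eq:onsager} with $b_i=1$. Then apply Jensen's inequality to the positive quadratic form with kernel $F_0$. We get
\[
P\ge\iint F_0(t-t')\dd n(t)\dd n(t')-0.894\,N^{4/3}.
\]
Since $S_0\le\kappa$, formula \eqref{eq:v} shows that
\[
\frac{v_\tau(u)+v_\tau(-u)}2\le\frac{1+e^{-|u|}}2-\kappa(u)+\tau\le F_0(u)+\tau .
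\]
As $\tau N^2=0.4\,N^{4/3}$, we conclude that
\begin{equation}\label{eq:I1}
I_1\ge-1.294\,N^{4/3}.
\end{equation}

\medskip\noindent{\bf The term $I_2$.} By the choice of $R$ we have $I_2=Q^2-\frac12\iint J\dd n\dd n$, where
\[
J(t,t')=f(t)\big(1-v_\tau(t-t')\big)+f(t')\big(1-v_\tau(t'-t)\big).
\]
We claim that
\begin{equation}\label{eq:J}
J(t,t')\le f(t)f(t')+0.32\,\alpha^{-2}.
\end{equation}
By symmetry assume that $u=t'-t\ge0$. Put $b=(\alpha+\frac12)^2\tau\le0.4162$. Completing the square in $g_s$ gives
\[
e^{(\alpha+1/2)u}\kappa(u)\le\sqrt{\frac\tau\pi}\int_0^1e^{by^2}\dd y\le\sqrt{\frac\tau\pi}\;\frac{2+e^b}3\le\frac{0.42}\alpha .
\]
We also have $f(t')\le e^{\alpha u}f(t)$. So \eqref{eq:v} yields
\[
J(t,t')\le f(t)\Big[1-\Big(1-\frac{0.84}\alpha\Big)e^{-u}\Big]
=f(t)\Big[1-\beta e^t\,\frac{\alpha e^{-t'}}{1+\alpha}\Big],
\]
where $\beta=(1+1/\alpha)(1-0.84/\alpha)$. The last inequality in \eqref{eq:f} implies
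\[
f(t')+\beta e^t\,\frac{\alpha e^{-t'}}{1+\alpha}\ge\min\{1,\beta e^t\}.
\]
Moreover $f(t)\le e^{\alpha t}/(1+\alpha)$ for all $t$. It follows that
\begin{align*}
J(t,t')-f(t)f(t')&\le\sup_{y>0}\frac{y^\alpha(1-\beta y)}{1+\alpha}
=\frac1{\alpha^2}\Big(1+\frac1\alpha\Big)^{-2\alpha-2}\Big(1-\frac{0.84}\alpha\Big)^{-\alpha}\\
&\le\frac{e^{-2}}{\alpha^2}\Big(1-\frac{0.84}{25}\Big)^{-25}<\frac{0.32}{\alpha^2}.
\end{align*}
This proves \eqref{eq:J}, and therefore
\begin{equation}\label{eq:I2}
I_2\ge\tfrac12Q^2-0.16\,N^{4/3}.
\end{equation}

\medskip\noindent{\bf The term $I_3$.} Let $w=|x|\xi^2$. By the IMS formula, $I_3=q(\gamma)$ with
\[
q(u)=\frac12\int|\nabla(\sqrt w\,u)|^2-\int V|\sqrt w\,u|^2,\qquad
V(x)=\frac{f'(t)^2}{8|x|^2f(t)^2(1-f(t))}.
\]
The Cwikel--Lieb--Rozenblum bound, with Lieb's constant \cite{Li80}, states that $-\Delta-W$ on $L^2(\R^3)$ has at most $0.116\int W_+^{3/2}$ negative eigenvalues. Taking spin into account, we get
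\[
\Num_q(\lambda)\le0.116\cdot2^{5/2}\int(V-\lambda/w)_+^{3/2}\dd x .
\]
Hence, by \eqref{eq:pauli},
\[
-I_3\le0.116\cdot2^{5/2}\cdot\frac25\int wV^{5/2}\dd x
\le\frac{0.01823}R\int_\R\frac{(f')^5e^{-t}}{f^4(1-f)^{5/2}}\dd t .
\]
For $t\le0$ we have $f'=\alpha f$ and $1-f\ge\alpha/(1+\alpha)$. This part of the integral is at most $\alpha^5(1+1/\alpha)^{5/2}/(\alpha^2-1)$. For $t\ge0$ we have $f'=1-f$, so the integrand is at most $f'/f^4$. That part is at most $(1+\alpha)^3/3$. For $\alpha\ge25$ the two parts add up to less than $1.48\,\alpha^3$. With \eqref{eq:R} we obtain
\begin{equation}\label{eq:I3}
I_3\ge-0.062\,N^{4/3}.
\end{equation}

\medskip\noindent{\bf Conclusion.} Insert \eqref{eq:I1}, \eqref{eq:I2} and \eqref{eq:I3} into \eqref{eq:master}. Using \eqref{eq:R} and $N<1.0804\,Z$, we find
\[
\tfrac12Q^2\le1.516\,N^{4/3}+0.287\,ZN^{1/3}<1.98\,Z^{4/3}.
\]
This contradicts $Q\ge2Z^{2/3}$. \qed

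\section{Proof of Proposition \ref{pro:kernel}: Analysis of the kernel $k$}\label{sec:kernel}

We use the coordinates of Section \ref{sec:log} with $R=1$. Start from the identity
\[
2(|x|^3x-|y|^3y)\cdot(x-y)=(|x|^3+|y|^3)|x-y|^2+(|x|^3-|y|^3)(|x|^2-|y|^2).
\]
Since $\partial_tG=-G^3\sinh t$, it gives
\[
k(x,x')=|x||x'|\,(DG)(t-t',\omega\cdot\omega'),\qquad
D=17\cosh\frac{3t}2+2\sinh\frac{3t}2\,\partial_t .
\]
In \eqref{eq:S} we now take
\[
\varphi(s)=(1+\mu s)e^{-\mu s},\qquad\mu=64-\tfrac14,
\]
and we abbreviate $\theta=\mu/16=255/64$. With $\nu=\sqrt{m^2+\mu}$ we have
\begin{equation}\label{eq:Sl}
S_\ell(t)=2m\,(1-\mu\partial_\mu)\frac{e^{-\nu|t|}}{2\nu}
=\frac m\nu\Big(1+\frac{\mu}{2\nu^2}+\frac{\mu|t|}{2\nu}\Big)e^{-\nu|t|}.
\end{equation}
Define the even continuous functions $F_\ell=D(e^{-m|t|}-S_\ell)$.

\begin{step}\label{st:sign}
We have $DS\ge0$ for $t\ne0$. Hence $DG\ge\sum_\ell F_\ell P_\ell$.
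\end{step}

\begin{proof}
It is enough to treat $t>0$. The quotient $-\partial_tS/S$ is the mean of the decreasing function $s\mapsto t/(2s)$ with respect to the weight $(1+\mu s)e^{-64s}g_s(t)h_s(c)$.

The Li--Yau inequality \cite{LY86} says that a positive solution $u$ of the heat equation on a closed $d$-manifold with non-negative Ricci curvature obeys $\partial_s\log u\ge|\nabla\log u|^2-d/(2s)$. So $sh_s(c)$ is non-decreasing in $s$. By Chebyshev's integral inequality, the mean can only grow if we replace $h_s(c)$ by $1/s$. After this replacement the integral in \eqref{eq:S} equals $e^{-8t}(t^{-1}+\theta)$. Therefore
\[
-\frac{\partial_tS}S\le8+\frac1{t(1+\theta t)} .
\]
We must show that this is at most $\frac{17}2\coth\frac{3t}2$. For $t\ge\frac23$ it is less than $\frac{17}2$. For $t\le\frac23$ it is at most $\frac{17}{3t}$, because the convex function $8t+(1+\theta t)^{-1}$ is less than $\frac{17}3$ at $t=0$ and at $t=\frac23$. Since $\coth y\ge\max\{1,1/y\}$, the claim follows.
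\end{proof}

For the kernel $(|x|^3+|y|^3)/|x-y|$, the positivity of the non-radial part was proved in \cite{HPS25}. The next step shows that this property survives both the virial term and the regularization.

\begin{step}\label{st:pd}
The function $F_\ell$ is positive definite for $\ell\ge1$, and $\sum_{\ell\ge0}F_\ell(0)<68$.
\end{step}

\begin{proof}
We may treat $m$ as a real number larger than $3/2$. The case $\ell=1$ then follows by a pointwise limit. We have
\[
De^{-m|t|}=\big(\tfrac{17}2-m\big)e^{-(m-3/2)|t|}+\big(\tfrac{17}2+m\big)e^{-(m+3/2)|t|}.
\]
The Fourier transform of this function is
\[
4m\operatorname{Re}\frac{7+ip}\zeta,\qquad\zeta=m^2-\frac94+p^2+3ip .
\]
Replacing $m$ by $\nu$ changes $\zeta$ into $\zeta+\mu$. So \eqref{eq:Sl} gives
\begin{align*}
\widehat F_\ell(p)&=4m\operatorname{Re}\Big[(7+ip)\Big(\frac1\zeta-\frac1{\zeta+\mu}-\frac\mu{(\zeta+\mu)^2}\Big)\Big]\\
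&=4m\mu^2\operatorname{Re}\frac{7+ip}{\zeta(\zeta+\mu)^2}.
\end{align*}
Let $p>0$ and $\vartheta=\arctan(p/7)$. Since $\operatorname{Re}\zeta\ge p^2$ and $\mu\ge21$,
\[
0<\arg\zeta\le\frac\pi2-\arctan\frac p3\le\frac\pi2-\vartheta,\qquad0<\arg(\zeta+\mu)\le\vartheta .
\]
Thus $\vartheta-\arg\zeta-2\arg(\zeta+\mu)$ lies in $[-\pi/2,\pi/2]$. This proves that the even function $\widehat F_\ell$ is non-negative.

Finally $F_\ell(0)=17\psi(m)$, where $\psi(m)=1-m/\nu-m\mu/(2\nu^3)$. The derivative $\psi'(m)=-3\mu^2/(2\nu^5)$ is increasing, so $\psi$ is convex. Hence
\[
\sum_{\ell\ge0}\psi(\ell+\tfrac12)\le\int_0^\infty\psi(m)\dd m=\frac{\sqrt\mu}2<4 .\qedhere
\]
\end{proof}

\begin{step}
Proposition \ref{pro:kernel} holds.
\end{step}

\begin{proof}
Steps \ref{st:sign} and \ref{st:pd}, together with \eqref{eq:onsager} for $b_i=|x_i|$, give
\[
\sum_{i\ne j}k(x_i,x_j)\ge\sum_{i,j}|x_i||x_j|F_0(t_i-t_j)-68\sum_i|x_i|^2 .
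\]
For the radial kernel we use the following estimate, which is proved in the Appendix.

\begin{lemma}\label{le:radial}
For all $t\in\R$ we have $F_0(t)\ge\frac{400}{27}\cosh t+0.4\cos(4.9\,t)$.
\end{lemma}

The cosine is positive definite, so it contributes a non-negative amount to the double sum. It remains to observe that
\[
\sum_{i,j}|x_i||x_j|\cosh(t_i-t_j)=N\sum_i|x_i|^2 .\qedhere
\]
\end{proof}

\section*{Appendix: A technical lemma}

\begin{proof}[Proof of Lemma \ref{le:radial}]
Let $t\ge0$. For $\ell=0$ we have $\nu=8$ and $De^{-t/2}=8e^t+9e^{-2t}$. By \eqref{eq:Sl},
\begin{align*}
DS_0(t)&=e^{-8t}\Big[\frac{17}{16}\Big(1+\frac\theta8+\theta t\Big)\cosh\frac{3t}2-(1+\theta t)\sinh\frac{3t}2\Big]\\
&\le L(t):=(0.296+0.125\,t)e^{-6.5t}+(1.296+4.11\,t)e^{-9.5t}.
\end{align*}
Both summands of $L$ are decreasing and convex on $[0,\infty)$. It suffices to prove that
\[
\Phi(t):=\frac{16}{27}e^t-\frac{200}{27}e^{-t}+9e^{-2t}-L(t)-0.4\cos(4.9\,t)
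\]
is non-negative. For $t\ge1.2$, the function $\Phi(t)+0.4\cos(4.9\,t)$ is increasing and larger than $0.55$. So $\Phi>0$ there.

On $[0,1.2]$ we use the following values, which are rounded down.
\begin{center}
\begin{tabular}{c|cccccccc}
$t$ & $0$ & $0.1$ & $0.2$ & $0.25$ & $0.3$ & $0.35$ & $0.4$ & $0.5$\\
$\Phi(t)$ & $0.193$ & $0.146$ & $0.064$ & $0.034$ & $0.017$ & $0.014$ & $0.022$ & $0.060$\\ \hline
$t$ & $0.6$ & $0.7$ & $0.8$ & $0.9$ & $1.0$ & $1.1$ & $1.2$ & \\
$\Phi(t)$ & $0.097$ & $0.108$ & $0.087$ & $0.050$ & $0.028$ & $0.060$ & $0.184$ &
\end{tabular}
\end{center}
Since $L$ is convex,
\[
\Phi''(t)\le\Big(\frac{16}{27}e^t-\frac{200}{27}e^{-t}+36e^{-2t}\Big)+9.604\cos(4.9\,t).
\]
The bracket decreases on $[0,1.2]$. At $t=0$, $0.4$ and $0.96$ it is less than $29.2$, $12.1$ and $4$, respectively. The cosine is negative on $[0.4,0.96]$. Hence $\Phi''\le39$ on $[0,0.4]$ and $\Phi''\le14$ on $[0.4,1.2]$.

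If $\Phi''\le C$ on an interval of length $d$, then $\Phi$ is at least the smaller of its endpoint values minus $Cd^2/8$. For our grid this loss is less than $0.049$ on $[0,0.2]$, less than $0.013$ on $[0.2,0.4]$, and less than $0.018$ on $[0.4,1.2]$. In each range the tabulated values exceed the loss, so $\Phi>0$.
\end{proof}

\end{document}
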